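\documentclass[10pt,reqno,a4paper]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\lk}{\operatorname{lk}}
\title{Flag spheres with vanishing $\gamma_2$ in dimension $3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the flag triangulations of the $3$-sphere for which the Charney--Davis inequality is an equality. This proves the conjecture of Lutz and Nevo for $3$-spheres. We show that the associated reflection $4$-manifold is virtually a mapping torus up to homotopy, and then decompose this mapping torus as Bucher--Neofytidis and Kastenholz do in their work on simplicial volume.
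\end{abstract}

\maketitle

\section{Introduction}

Flag spheres are the local models of non-positively curved cubical manifolds. A simplicial complex is \textbf{flag} if any set of pairwise adjacent vertices spans a simplex. For a flag triangulation $L$ of $S^3$ with $f_0$ vertices and $f_1$ edges put
\[
  \gamma_2(L)=f_1-5f_0+16 .
\]
A \textbf{square}, respectively an \textbf{octahedron}, is an induced subcomplex that is a join of two, respectively three, pairs of non-adjacent vertices. The join of four such pairs is the \textbf{octahedral $3$-sphere}. We call $L$ a \textbf{suspension} if it is the join of a pair of non-adjacent vertices with a flag $2$-sphere. Given two flag $3$-spheres and in each a vertex whose link is an octahedron, we can delete these vertices and identify their links. The result is a flag $3$-sphere, called an \textbf{octahedral sum}.

Charney and Davis \cite{CD} conjectured that $\gamma_2(L)\geq 0$, and Davis and Okun \cite{DO} proved this using $L^2$-homology. It is the flag counterpart of the lower bound theorem, in which equality characterizes the stacked spheres \cite{Walkup}. Lutz and Nevo \cite[Conjecture~6.1]{LN} proposed a description of the flag spheres with $\gamma_2=0$ in every dimension at least $3$. To our knowledge it was open in each of these dimensions. For $3$-spheres it is the equivalence of (i) and (ii) below. We do not treat higher dimensions.

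\begin{theorem}\label{thm:main}
For a flag triangulation $L$ of $S^3$ the following are equivalent:
\begin{enumerate}[(i)]
\item $\gamma_2(L)=0$.
\item There is a sequence of flag spheres from $L$ to the octahedral $3$-sphere in which each step contracts an edge whose link is a square.
\item $L$ is obtained from suspensions by octahedral sums.
\end{enumerate}
\end{theorem}

The proof passes through dimension $4$. Let $W$ be the right-angled Coxeter group of $L$ and $\Sigma$ its Davis complex \cite{Davis}. Then $M_L=\Sigma/[W,W]$ is a closed aspherical $4$-manifold, and $\chi(M_L)=2^{f_0-4}\gamma_2(L)$. We deduce Theorem~\ref{thm:main} from the following statement.

\begin{theorem}\label{thm:torus}
If $\gamma_2(L)=0$, then a finite cover of $M_L$ is homotopy equivalent to the mapping torus of a homeomorphism of a closed orientable Haken $3$-manifold.
\end{theorem}

The deduction uses the idea with which Kastenholz \cite{Kas}, following Bucher and Neofytidis \cite{BN}, shows that $4$-dimensional open books have zero simplicial volume. One passes to a power of the monodromy and cuts the fibre along its JSJ tori. By rigidity the hyperbolic pieces give products with a circle, the Seifert pieces carry a circle direction already, and the interfaces are amenable. In \cite{Kas} these circles produce small fundamental cycles. Here they produce the poles of suspensions, and the interfaces become octahedra.

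The main difficulty is that no mapping torus is given. Known results \cite{DO,Agol,Kielak,HK} show that $W$ is virtually $N\rtimes\Z$ for a Poincar\'e duality group $N$ of dimension $3$; see also \cite{FIK}. But such groups are not known to be $3$-manifold groups, and the rigidity above is not available for them. We therefore look for a fibration in the span of the classes dual to walls. We first show that the kernel of every non-zero integral class in this span has vanishing first $L^2$-Betti number. Then we show that, in a finite cover, one of these kernels is finitely generated. It can then be fibred a second time, which makes it virtually a $3$-manifold group.

\section{Reflection manifolds in dimension $4$}

In this section we assume $\gamma_2(L)=0$ and prove Theorem~\ref{thm:torus}. Let $V$ be the vertex set of $L$, and let $W_I\leq W$ be the subgroup generated by $I\subset V$. By \cite[Sections~10 and~11]{DO}, the Coxeter group of a flag $2$-sphere is $L^2$-acyclic, and that of a flag $3$-sphere has $b^{(2)}_i=0$ for $i\neq 2$. Since $\chi(M_L)=0$, the group $W$ is $L^2$-acyclic.

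\medskip
\paragraph{\textbf{Walls}}
A \textbf{wall} of type $s\in V$ is the fixed set $\Y_r\subset\Sigma$ of a conjugate $r$ of $s$. It separates $\Sigma$ into two half-spaces, and it crosses only those edges of the Cayley graph $\Sigma^{(1)}$ that are labelled $s$. Its stabilizer is conjugate to $\langle s\rangle\times W_{\lk s}$ and acts cocompactly on it. Distinct walls of the same type are disjoint. The parity of the letter $s$ co-orients them, invariantly under the torsion-free group $G_0=[W,W]$.

Let $H\leq G_0$ have finite index. Counting signed crossings with one $H$-orbit of walls defines a homomorphism $H\to\Z$, which we call a \textbf{wall class}. Let $\V(H)\subset H^1(H;\R)$ be the span of the wall classes. A wall class restricts to a sum of wall classes on any subgroup of finite index.

Let $G_{i+1}$ be the subgroup of $G_i$ on which all wall classes of $G_i$ are even, and let $K_i$ be the subgroup on which they all vanish. Put $K_{-1}=G_0$. These groups are normal in $W$, each $G_i$ has finite index, $G_i/K_i$ is free abelian of finite rank, and $K_i\leq K_{i-1}\leq G_i$. The following argument is essentially Agol's \cite{Agol}.

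\begin{lemma}\label{lem:chain}
The intersection of the $G_i$ is trivial.
\end{lemma}

\begin{proof}
Suppose that $G_i\leq W'\leq W$, where $(W',V')$ is a right-angled Coxeter system and $V'$ consists of reflections of $W$. For $s\in V'$ let $p_s\colon W'\to\Z/2$ be the parity of the letter $s$. Then $p_s(w)$ is the number, modulo $2$, of walls in $W'\Y_s$ that separate $1$ from $w$. Indeed, both are homomorphisms, and they agree on each $t\in V'$ because $t$ permutes the walls separating $1$ from $t$ and preserves only $\Y_t$ among them. Hence $G_{i+1}\leq\ker p_s$.

The group $\ker p_s$ is again a right-angled Coxeter group, on the reflections $t$ and $sts$ with $t\in V'\setminus\{s\}$. If $g\in\bigcap_jG_j$ is a word in $V'$ that contains $s$, then it is a shorter word in these new generators. Starting from $(W,V)$ and repeating, we get $g=1$.
\end{proof}

So $G_0$ is residually finite rationally solvable (RFRS), and it satisfies the Atiyah conjecture. Let $\D(G_0)$ be its Linnell skew field, and for $H\leq G_0$ let $\D(H)$ be the skew subfield generated by $\Q H$. We use the following properties (see \cite{Kielak} and \cite[Chapter~10]{Lueck}).
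\begin{itemize}
\item[(D1)] $b_i^{(2)}(H)=\dim_{\D(H)}H_i(H;\D(H))$.
\item[(D2)] If $J$ is normal in $H$, then $\D(J)$ and $H$ generate a crossed product $\D(J)*H/J$. If $H/J$ is finite, this ring is $\D(H)$. If $H/J$ is free abelian of finite rank, it is an Ore domain with field of fractions $\D(H)$.
\end{itemize}

\medskip
\paragraph{\textbf{Kernels in the span of the walls}}
The growth count in the next proof comes from the dimension theory of modules over crossed products \cite{BG}.

\begin{proposition}\label{prp:kernel}
Let $H\leq G_0$ have finite index, and let $\phi\colon H\to\Z$ be a non-zero element of $\V(H)$. Then $b_1^{(2)}(\ker\phi)=0$.
\end{proposition}

\begin{proof}
First let $\omega$ be a wall class. The group $H$ acts on the tree dual to the corresponding orbit of walls. Both $H$ and the edge stabilizers are $L^2$-acyclic, so the Mayer--Vietoris sequence shows that the vertex stabilizers are too. The group $\ker\omega$ acts on this tree with the same stabilizers. Hence it is $L^2$-acyclic.

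Now choose a basis $\omega_1,\dots,\omega_r$ of $\V(H)$ consisting of wall classes, and let $K$ be their common kernel. We may assume $r\geq2$. From here on we only use that $b_1^{(2)}(\ker\omega_j)=0$. So we may pass to a subgroup of finite index and assume that $H/K$ has a basis $x_1,\dots,x_r$ with $\omega_j(x_k)=0$ for $j\neq k$. Put
\[
  \Lambda=\D(K)*H/K,\qquad \mathcal M=H_1\bigl(\Lambda\otimes_{\Q H}C_*(\Sigma;\Q)\bigr).
\]
For $K\leq H'\leq H$ put $\Lambda'=\D(K)*H'/K$. Then $\Lambda\otimes_{\Q H}C_*=\Lambda'\otimes_{\Q H'}C_*$, and $\D(H')$ is flat over $\Lambda'$. By (D1), $b_1^{(2)}(H')=0$ if and only if $\mathcal M$ is a torsion module over $\Lambda'$.

Fix $m\in\mathcal M$, and write $x^a\in H$ for a lift of $a\in\Z^r$. For each $j$, the element $m$ is annihilated by a non-zero Laurent polynomial over $\D(K)$ that does not involve $x_j$. After multiplying on the left by a monomial, all its exponents are non-negative. Let $e^{(j)}$ be its leading exponent in the degree-lexicographic order, and let $c$ bound the entries of all the $e^{(j)}$.

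If $a\geq e^{(j)}$ coordinatewise, then $x^am$ is a $\D(K)$-linear combination of elements $x^bm$ with $b\geq0$ preceding $a$. Since $e^{(j)}_j=0$, this applies to every $a\geq0$ with at most one coordinate below $c$. Therefore
\begin{equation}\label{eq:growth}
  \dim_{\D(K)}\operatorname{span}\{x^am: a\geq 0,\ |a|\leq n\}=O(n^{r-2}).
\end{equation}
Suppose that $m$ is not torsion over $\D(K)*(\ker\phi/K)$. Then the elements $x^bm$ with $\phi(b)=0$ and $b\in[-n,n]^r$ are linearly independent, and their number grows like $n^{r-1}$. Multiplying them by $x^{(n,\dots,n)}$ contradicts \eqref{eq:growth}.
\end{proof}

\medskip
\paragraph{\textbf{Fibrations in the span of the walls}}
Kielak \cite{Kielak} proved that an infinite finitely generated RFRS group with $b^{(2)}_1=0$ has a finite index subgroup that maps onto $\Z$ with finitely generated kernel. We need control over the fibred class, so we prove the following variant. The method is Kielak's; see also \cite{Jaikin,OS}.

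\begin{proposition}\label{prp:fibre}
For some $n$ there is a non-zero $\phi\colon G_n\to\Z$ in $\V(G_n)$ with finitely generated kernel.
\end{proposition}

Let $H\leq G_0$, and let $\theta\colon H\to\R$ be a homomorphism with finitely generated image. The minimum of $\theta$ over the support is a valuation on $\D(\ker\theta)*H/\ker\theta$. It extends to a valuation $\nu_\theta$ on $\D(H)$. By (D2), $\nu_\theta$ is also the minimum over the support on $\D(J)*H/J$, for every normal subgroup $J$ of $H$ contained in $\ker\theta$. This has three consequences.
\begin{itemize}
\item[(V1)] The valuation $\nu_\theta$ is compatible with restriction to subgroups.
\item[(V2)] For non-zero $x\in\D(G_n)$, the function $\theta\mapsto\nu_\theta(x)$ is continuous on $\V(G_n)$. To see this, write $x$ as a fraction and take $J=K_n$.
\item[(V3)] Let $T$ be normal of finite index in $H$, with transversal $Q$. If $x=\sum_{q\in Q}x_qq$ with $x_q\in\D(T)$, then $\nu_\theta(x)=\min_q(\nu_\theta(x_q)+\theta(q))$. To see this, clear denominators and take $J=T\cap\ker\theta$.
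\end{itemize}

For each $i\geq0$ choose $\psi_i\in\V(G_i)$ with kernel $K_i$. Let $\Psi_i$ be the finite set of $G_0$-conjugates of $\pm\psi_i$. Every $\psi\in\Psi_i$ orders $K_{i-1}/K_i$. By (D2), $\D(K_{i-1})$ embeds in the skew field of Malcev--Neumann series on this ordered group with coefficients in $\D(K_i)$. So a non-zero element of $\D(K_{i-1})$ has a \textbf{$\psi$-leading coefficient}, well defined up to a factor in $K_i$.

Let $R$ be a $G_0$-invariant ring with $\Q K_i\subset R\subset\D(K_i)$. Let $R^+$ be the smallest subring of $\D(K_{i-1})$ that contains $R$ and $K_{i-1}$ and is closed under inverting those elements whose $\psi$-leading coefficient is a unit of $R$ for all $\psi\in\Psi_i$. It is $G_0$-invariant. The series with coefficients in $R$ form a ring that is closed under such inversions. Hence all coefficients of elements of $R^+$ lie in $R$.

For $0\leq i\leq n$ define $E^n_i\subset\D(K_{i-1})$ by
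\[
  E^n_n=\Q K_{n-1},\qquad E^n_i=(E^n_{i+1})^+\quad(i<n).
\]
These rings increase with $n$. Put $E_i=\bigcup_nE_i^n$.

\begin{lemma}\label{lem:exhaust}
$E_0=\D(G_0)$.
\end{lemma}

\begin{proof}
It suffices to show that every non-zero $x\in E_i^n$ is a unit of $E_i$. This holds as soon as the finitely many leading coefficients of $x$ are units of $E_{i+1}$.

First let $i=n$. By Lemma~\ref{lem:chain} there is $m\geq n$ such that the support of $x$ injects into $G_0/K_{m-1}$. We use induction on $m-n$. If $m=n$, then $x$ is a multiple of a group element. Otherwise its leading coefficients lie in $E^{n+1}_{n+1}$ and their supports inject into $G_0/K_{m-1}$, so they are units of $E_{n+1}$.

For $i<n$ the leading coefficients lie in $E^n_{i+1}$, and downward induction on $i$ finishes the proof.
\end{proof}

Fix $n\geq1$. For $0\leq i\leq n$ put $T_i=K_{i-1}\cap G_n$, and choose a transversal $Q_i\ni1$ of $T_i$ in $K_{i-1}$. The formula
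\[
  qx=\sum_{q'\in Q_i}\rho_i(x)_{qq'}\,q'\qquad(q\in Q_i)
\]
defines a ring homomorphism $\rho_i$ from $\D(K_{i-1})$ to matrices over $\D(T_i)$. For $\theta\in\V(G_n)$, call $x$ \textbf{$(\theta,i)$-good} if all entries of $\rho_i(x)$ lie in the $\nu_\theta$-closure of $\Q T_i$. The $(\theta,i)$-good elements form a ring that contains $K_{i-1}$.

\begin{lemma}\label{lem:good}
For every finite $X\subset E^n_i$ there is $\theta\in\V(G_n)$ such that all elements of $X$ are $(\theta,i)$-good and $(-\theta,i)$-good. If $i<n$, then $\theta$ can be chosen arbitrarily close to $\psi_i|_{G_n}$.
\end{lemma}

\begin{proof}
We use downward induction on $i$. For $i=n$ any $\theta$ works. Let $i<n$. The elements of $X$ arise from $K_{i-1}$ and a finite set $X'\subset E^n_{i+1}$ by finitely many ring operations and permitted inversions. Add to $X'$ the inverses of the $\pm\psi_i$-leading coefficients of the elements that are inverted. Let $\theta'$ be given by the induction hypothesis for $\{qyq^{-1}:q\in Q_i,\ y\in X'\}$. Fix a sign and put
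\[
  \psi=\pm\psi_i,\qquad\theta=\pm(\psi_i|_{G_n}+\varepsilon\theta'),\qquad\varepsilon>0 .
\]
On $T_{i+1}$ we have $\theta=\pm\varepsilon\theta'$. So for $y\in X'$ and $q\in Q_i$ we can write
\[
  qy=(qyq^{-1})q=\sum_{k\in Q_{i+1}}c_kkq
\]
with $c_k$ in the $\nu_\theta$-closure of $\Q T_{i+1}$. Since $kq\in T_iQ_i$, the element $y$ is $(\theta,i)$-good.

It remains to check that each of the finitely many inversions preserves goodness for all small $\varepsilon$. Write the element to be inverted as $x=ck(1-z)$, where $c^{-1}\in X'$, $k\in K_{i-1}$ and $\nu_\psi(z)>0$. If $x$ is good, then so is $z=1-k^{-1}c^{-1}x$. By (V3),
\[
  \nu_\psi(\rho_i(z)_{qq'})+\psi(q')-\psi(q)>0\qquad\text{for all }q,q'\in Q_i .
\]
By (V1) and (V2), these inequalities persist for small $\varepsilon$ when $\nu_\psi$ is replaced by $\nu_\theta$. The terms $\psi(q')-\psi(q)$ telescope in matrix products, so $\rho_i(z)^j\to0$ with respect to $\nu_\theta$. Thus $\sum_j\rho_i(z)^j$ converges to $\rho_i((1-z)^{-1})$, and $x^{-1}$ is good.
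\end{proof}

\begin{proof}[Proof of Proposition~\ref{prp:fibre}]
The finite free $\Q G_0$-complex $C_*(\Sigma;\Q)$ becomes acyclic over $\D(G_0)$, so it has a chain contraction $h$ there. By Lemma~\ref{lem:exhaust}, the entries of $h$ lie in $E_0^n$ for some $n\geq1$. Apply Lemma~\ref{lem:good} to them. We can take $\theta\neq0$, because $\psi_0\neq0$ by Lemma~\ref{lem:chain}.

View $C_*(\Sigma;\Q)$ as a $\Q G_n$-complex. Then $\rho_0(h)$ contracts it over $\D(G_n)$. A close approximation $h'$ of $\rho_0(h)$ over $\Q G_n$ satisfies $\partial h'+h'\partial=1-P$, where all entries of $P$ have positive $\nu_\theta$. Over the rational Novikov ring of $\theta$, the chain map $1-P$ is both invertible and null-homotopic. So the Novikov homology vanishes. The same holds for $-\theta$.

By Sikorav's theorem (see \cite[Section~3]{Kielak}), a character with vanishing first Novikov homology lies in the Bieri--Neumann--Strebel invariant. This invariant is open, and an integral character $\phi$ has finitely generated kernel if both $\phi$ and $-\phi$ belong to it \cite{BNS}. Hence a multiple of a rational point of $\V(G_n)$ near $\theta$ is as required.
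\end{proof}

\medskip
\paragraph{\textbf{The fibre}}
We use the following theorem of Hillman and Kochloukova \cite{HK}. Let $G$ be a Poincar\'e duality group of dimension $d\in\{3,4\}$ with $\chi(G)=0$. If an epimorphism $G\to\Z$ has finitely generated kernel, then this kernel is a Poincar\'e duality group of dimension $d-1$.

\begin{proof}[Proof of Theorem~\ref{thm:torus}]
Take $\phi$ from Proposition~\ref{prp:fibre} and write $G_n=N\rtimes\langle t\rangle$ with $N=\ker\phi$. Then $N$ is a Poincar\'e duality group of dimension $3$. It is RFRS, and $b_1^{(2)}(N)=0$ by Proposition~\ref{prp:kernel}. By Kielak's theorem, a finite index subgroup of $N$ maps onto $\Z$ with finitely generated kernel. This kernel is a Poincar\'e duality group of dimension $2$, hence a closed surface group \cite{EL}. So $N$ is virtually the fundamental group of an aspherical surface bundle over the circle.

Choose a characteristic finite index subgroup of $N$ that is the fundamental group of an orientable finite cover $F$ of this bundle. Since $F$ is Haken, conjugation by $t$ is induced by a homeomorphism of $F$ \cite{Waldhausen}. Its mapping torus is aspherical, and its fundamental group has finite index in $G_0$.
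\end{proof}

\section{Flag spheres in dimension $3$}

We now prove Theorem~\ref{thm:main}. Counting vertices and edges shows that $\gamma_2$ vanishes on suspensions, is additive under octahedral sums, and is unchanged by the contractions in (ii). So each of (ii) and (iii) implies (i). Call $L$ \textbf{prime} if every octahedron in $L$ is the link of a vertex. We first reduce the converse implications to the following statement.

\begin{proposition}\label{prp:prime}
A prime flag $3$-sphere with $\gamma_2=0$ is a suspension.
\end{proposition}

For a square $C\subset L$, let $C^\perp$ be the subcomplex induced on the common neighbours of its four vertices. It is an induced subgraph of the link of an edge of $C$, and this link is a cycle. If $C^\perp$ is the whole cycle, then $L$ contains the $3$-sphere $C*C^\perp$. In that case $L=C*C^\perp$ is a suspension.

\medskip
\paragraph{\textbf{Composite spheres}}
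Let $\gamma_2(L)=0$. An octahedron cuts $L$ into two balls, and coning off their boundaries gives flag spheres $L_1$ and $L_2$ with octahedral sum $L$. Both have $\gamma_2=0$, by additivity and the Davis--Okun inequality. If the octahedron is not a link, then each ball has at least two interior vertices, so $L_1$ and $L_2$ have fewer vertices than $L$. Induction and Proposition~\ref{prp:prime} now give (iii). For (ii) we need a lemma in dimension $2$.

\begin{lemma}\label{lem:disc}
Let $S$ be a flag $2$-sphere. Let $D\subset S$ be a disc that is bounded by a square and has at least two interior vertices. Then some edge with an endpoint in the interior of $D$ lies in no square of $S$.
\end{lemma}

\begin{proof}
We may assume that $D$ is minimal among such discs. Let $a,b,a',b'$ be its boundary vertices in cyclic order.

Suppose that an interior vertex is adjacent to two opposite boundary vertices, say $a$ and $a'$. This divides $D$ into two discs. By minimality, each consists of two triangles or is the cone on a square. So $D$ is the join of $\{a,a'\}$ with a path $b=p_0,p_1,\dots,p_k=b'$, where $k\geq3$. A square containing $p_0p_1$ would have to be $p_0p_1p_2p_3$. But $p_3$ is not adjacent to $p_0$.

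Otherwise, every square through an interior vertex stays in $D$. By minimality it is the link of an interior vertex of degree $4$. If the lemma fails, we thus find an interior vertex $x$ of degree $4$. An edge at $x$ gives a second one, $y$, adjacent to $x$. The edge $xy$ gives a third, adjacent to both. A flag $2$-sphere with a triangle of vertices of degree $4$ is an octahedron, and an octahedron contains no such disc $D$.
\end{proof}

Let $\gamma_2(L)=0$, and assume that $L$ is not the octahedral $3$-sphere. Contracting an edge that lies in no square gives a flag sphere \cite[Section~6]{LN}. So by induction, (ii) follows once we find such an edge whose link is a square. If $L$ contains no octahedron, then by Proposition~\ref{prp:prime} it is the suspension of a $2$-sphere without squares, and any edge of that $2$-sphere will do.

Otherwise, choose a minimal ball $B\subset L$ that is bounded by an octahedron $O$ and has at least two interior vertices. Let $L_1=B\cup(v*O)$, where $v$ is a new vertex. We claim that $L_1$ is a suspension. By minimality, every octahedron in $B$ other than $O$ is the link of an interior vertex of $B$. If no octahedron of $L_1$ contains $v$, then $L_1$ is prime and the claim follows. An octahedron containing $v$ has the form $C*\{v,x\}$, where $O=C*\{c,c'\}$ and $x$ is interior to $B$. Either $x$ is adjacent to $c$, or $C*\{x,c\}$ is the link of an interior vertex. In both cases $x$ is joined to $c$ in $C^\perp\setminus\{v\}$, and likewise to $c'$. So $C^\perp\subset L_1$ contains a cycle, which proves the claim.

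Write $L_1=\{p,p'\}*S$. Since $B$ has at least two interior vertices, $v$ lies in $S$, and $B=\{p,p'\}*D$ for a disc $D$ as in Lemma~\ref{lem:disc}. The lemma gives an edge $xy$ of $S$, with $x$ interior to $B$, that lies in no square of $S$ and hence in no square of $L_1$. Its link is a square. Suppose that $xyzy'$ is a square of $L$. Then $z\notin B$ and $y,y'\in O$, so $xyvy'$ is a square of $L_1$. This contradiction proves (ii).

\medskip
\paragraph{\textbf{Prime spheres}}
It remains to prove Proposition~\ref{prp:prime}. We begin with the decomposition used in \cite{BN,Kas}.

\begin{lemma}\label{lem:tree}
If $\gamma_2(L)=0$, then a finite index subgroup $G\leq G_0$ acts without inversions on a tree $\T$, possibly a point, with the following properties. Every edge stabilizer is virtually $\Z^3$, and every vertex stabilizer has a finite index subgroup with infinite centre.
\end{lemma}

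\begin{proof}
Let $f\colon F\to F$ be given by Theorem~\ref{thm:torus}. The JSJ tori of $F$ are unique up to isotopy and cut $F$ into hyperbolic and Seifert pieces \cite{Bonahon}. After an isotopy and passing to a power, $f$ preserves each piece, each torus and its sides. Let $G$ be the fundamental group of the mapping torus, and let $\T$ be the Bass--Serre tree of the induced splitting. The edge groups are of the form $\Z^2\rtimes\Z$, and the vertex groups are $\pi_1P\rtimes\Z$ for the pieces $P$.

Since $W$ is a CAT(0) group, its virtually solvable subgroups are virtually abelian \cite[II.7.8]{BH}. This deals with the edge groups and with the pieces whose fundamental group is virtually solvable. Any other Seifert piece has a hyperbolic base. Its fibre then generates a characteristic infinite cyclic subgroup of $\pi_1P$, whose centralizer has index at most $2$ in the vertex group. If $P$ is hyperbolic, then $\operatorname{Out}(\pi_1P)$ is finite by Mostow--Prasad rigidity, so the vertex group is virtually $\pi_1P\times\Z$.
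\end{proof}

We also need two facts about Coxeter groups, which we state in the right-angled case.
\begin{itemize}
\item[(C1)] Every free abelian subgroup of $W$ has a finite index subgroup that is conjugate into a product $\langle w_1\rangle\times\dots\times\langle w_k\rangle$. Here $w_j\in W_{I_j}$, and the $W_{I_j}$ are infinite, irreducible and commute pairwise \cite[Theorem~6.8.2]{Krammer}.
\item[(C2)] If $W_I$ is irreducible and $|I|\geq3$, then its finite index subgroups have trivial centre \cite{Qi}. Hence, if a finite index subgroup of an arbitrary $W_I$ has infinite centre, then $I$ contains two non-adjacent vertices that are adjacent to all other vertices of $I$.
\end{itemize}

\begin{proof}[Proof of Proposition~\ref{prp:prime}]
Suppose that $L$ is prime, has $\gamma_2(L)=0$ and is not a suspension. Let $U$ be the set of vertices whose link is an octahedron.

Let $C$ be a square. If $x,y\in C^\perp$ are non-adjacent, then $C*\{x,y\}$ is a link, so $x$ and $y$ have a common neighbour in $C^\perp$. As $C^\perp$ is not a cycle, it is a path with at most three vertices, possibly empty. This has two consequences.

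First, no two vertices $v,v'\in U$ are adjacent. Otherwise $C=\lk(vv')$ is a square, and $C^\perp$ contains four distinct vertices: $v$, $v'$, the antipode of $v'$ in $\lk v$, and the antipode of $v$ in $\lk v'$.

Second, suppose that $k\geq3$ in (C1). Any two of the sets $I_j$ together contain a square $C$, and the remaining ones lie in $C^\perp$. So $k=3$, and each $I_j$ is a non-adjacent pair. Thus $W$ contains no $\Z^4$, and every subgroup $\Z^3$ is virtually conjugate into $W_O$ for an octahedron $O$. Since $L$ is prime, every subgroup $\Z^3$ is commensurable with the stabilizer of a wall whose type is in $U$.

Take $G$ and $\T$ from Lemma~\ref{lem:tree}. By (C2), $\T$ is not a point, so $U\neq\emptyset$. We claim that $H=G\cap W_{V\setminus U}$ fixes a vertex of $\T$. If not, then since $H$ is finitely generated, some $g\in H$ translates along an axis in $\T$ \cite[I.6.5]{Serre}. Let $m$ be the midpoint of an edge $e$ on this axis. Choose a wall $\Y$ with type in $U$ and a subgroup $A\cong\Z^3$ that has finite index in the stabilizers of both $e$ and $\Y$.

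The $4$-manifold $X=\Sigma/A$ is homotopy equivalent to the $3$-torus. So $H^1_c(X;\Z/2)\cong H_3(X;\Z/2)=\Z/2$, and $X$ has at most two ends. The closed hypersurface $\Y/A$ separates $X$, and its inclusion is a homotopy equivalence. So it bounds no compact region, and each of its sides has exactly one end.

Let $\pi\colon\Sigma\to\T$ be a $G$-equivariant map. Then $\pi^{-1}(m)/A$ is compact, because $G$ acts cocompactly on $\Sigma$. For $j\to\infty$, the images under $\pi$ of the vertices $g^j$ and $g^{-j}$ go to infinity on opposite sides of $m$. So their images in $X$ leave every compact set and are separated by $\pi^{-1}(m)/A$. On the other hand, $g$ is a word in $V\setminus U$, so all its powers lie on the same side of $\Y$. This side of $\Y/A$ has only one end, a contradiction. The claim follows.

By Lemma~\ref{lem:tree}, an element $z$ of infinite order therefore centralizes a finite index subgroup $H'$ of $H$. For $v\in U$ we have $\lk v\subset V\setminus U$, so $H'$ contains a copy of $\Z^3$. Since $W$ contains no $\Z^4$, a non-trivial power of $z$ lies in $H'$. By (C2), there are non-adjacent $a,a'\in V\setminus U$ that are adjacent to all other vertices of $V\setminus U$.

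Let $v\in U$. If the octahedron $\lk v$ contains one of $a$ and $a'$, then the other is its antipode. If it contains neither, then $L$ contains the $3$-sphere $\{a,a'\}*\lk v$, which misses $v$; this is impossible. So $v$ is adjacent to both $a$ and $a'$. Hence $L$ is a suspension, contrary to our assumption.
\end{proof}

This completes the proof of Theorem~\ref{thm:main}. Mapping tori of closed $3$-manifolds have zero simplicial volume \cite{BN}, so Theorem~\ref{thm:torus} has a further consequence.

\begin{corollary}
Let $L$ be a flag triangulation of $S^3$. If $\chi(M_L)=0$, then the simplicial volume of $M_L$ vanishes.
\end{corollary}

The converse implication is a question of Gromov, studied for these manifolds in \cite{Milizia,LW}. Finally, the assumption $\gamma_2=0$ cannot be dropped from Proposition~\ref{prp:prime}. Venturello \cite{Venturello} constructed a flag $3$-sphere on twelve vertices that is not a suspension, although all its induced $2$-spheres are vertex links.

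\end{document}
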